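# Finiteness of singular equivalences between Gorenstein isolated singularities

Claude

*Autonomous unpublished manuscript*

## Summary

We study how many commutative singularities can have the same singularity category. The main results are the following.

(i) A complex Gorenstein isolated singularity, of any dimension and codimension, is determined by its dg singularity category up to Knörrer periodicity and *finitely many* possibilities. The same holds for the relative singularity category of a non-commutative resolution.

(ii) For complete intersections of positive dimension and codimension at least two, there is exactly one possibility.

(iii) Over $\mathbb Q$, uniqueness fails. There are two non-isomorphic Gorenstein isolated threefold singularities, neither a hypersurface, with the same dg singularity category.

We do not decide whether uniqueness always holds for non-hypersurfaces over $\mathbb C$.

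## 1. Introduction

Buchweitz [Bu] attached to a Gorenstein ring $R$ the singularity category
$$\mathcal D_{sg}(R)=\mathcal D^b(\operatorname{mod}R)/\operatorname{Perf}(R).$$
In his thesis [K1], Kalck introduced the relative singularity category $\Delta_R(A)=\mathcal D^b(\operatorname{mod}A)/\operatorname{Perf}(R)$ of a non-commutative resolution $A$. He showed, in joint work with Yang, that it determines $\mathcal D_{sg}(R)$, and that the converse holds for Auslander resolutions. It remains to ask how much either category knows about $R$. We recall some answers.

- (a) Adding two squares to the equation of a hypersurface does not change the singularity category (Knörrer [Kn]).
- (b) Among isolated hypersurface singularities of a given dimension, the dg singularity category determines the singularity (Hua and Keller [HK]).
- (c) Let $R$ be a Gorenstein isolated singularity and let $\mathcal D_{sg}(R)\simeq\mathcal D_{sg}(S)$. Then $S$ is a Gorenstein isolated singularity. If the dimensions differ, then both rings are hypersurfaces, and a dg equivalence exists only in the situation of (a) (Kalck [K2, Theorem 1.4, Corollary 2.5]).

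This leaves Gorenstein isolated singularities of equal dimension and higher codimension. The proof of (b) identifies $HH^0$ of the category with the Tyurina algebra and applies the Mather–Yau theorem. In general, $HH^0$ need not be a quotient of $R$, and one cannot interpolate linearly between two systems of equations. We use the whole Hochschild complex instead.

### 1.1. Setup

Except in Section 6, we work over $\mathbb C$. A *singularity* is a commutative complete local Noetherian $\mathbb C$-algebra with residue field $\mathbb C$ which is not regular. We write $\mathcal D^{dg}_{sg}(R)$ for the dg quotient enhancing $\mathcal D_{sg}(R)$.

**Definition 1.1.** Two singularities are *partners* if their dg singularity categories are quasi-equivalent over $\mathbb C$.

### 1.2. Main result

**Theorem 1.2.** *Let $R$ be a Gorenstein isolated singularity. Up to isomorphism, $R$ has only finitely many partners in each Krull dimension. If $R$ is not a hypersurface, then it has only finitely many partners altogether.*

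**Remark 1.3.** (a) No grading, resolution or special form of the equations is assumed.

(b) The analogous statement for derived categories of smooth projective varieties is false. Anel and Toën [AT] used deformation theory to show that there are at most countably many Fourier–Mukai partners, and Lesieutre [Le] found a threefold with infinitely many.

(c) Commutativity is essential. Already an even-dimensional node has uncountably many non-commutative partners, see [K2, Remark 1.5].

By [K1, Subsection 5.4], $\mathcal D_{sg}(R)$ is the quotient of $\Delta_R(A)$ by its subcategory of homologically finite objects. Hence a quasi-equivalence between relative singularity categories induces one between singularity categories, and we obtain the following.

**Corollary 1.4.** *Let $R$ be a Gorenstein isolated singularity with a non-commutative resolution $A$. In each dimension, only finitely many Gorenstein isolated singularities $S$ have a non-commutative resolution $A'$ such that $\Delta_S(A')$ and $\Delta_R(A)$ are quasi-equivalent.*

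### 1.3. Uniqueness

One may hope to replace "finitely many" by "one". We prove this for complete intersections, and we show that it cannot hold over all fields of characteristic zero.

**Theorem 1.5.** *Let $R$ be an isolated complete intersection singularity of dimension at least one and codimension at least two. Then every partner of $R$ is isomorphic to $R$.*

**Theorem 1.6.** *Let $D$ be a central division algebra of degree three over a field $K$ of characteristic zero. Let $X$ and $X'$ be the Severi–Brauer surfaces of $D$ and $D^{op}$. Their completed anticanonical rings are non-isomorphic Gorenstein isolated singularities over $K$. Their dg singularity categories are quasi-equivalent over $K$.*

### 1.4. Idea of the proof

Generators $x_1,\dots,x_e$ of the maximal ideal $\mathfrak m$ act centrally on the singularity category. They define a curved deformation
$$\Phi_R=\xi_1x_1+\dots+\xi_ex_e,\qquad \deg\xi_i=2.$$
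Modulo a power of $(\xi)$, all such deformations of a fixed category are parametrized by a scheme of finite type. We prove the following in Propositions 3.3 and 4.2.

**Key Statement.** *There are integers $N$ and $m$, depending only on the category and the dimension, with the following properties.*

1. *The completion of $R$ is determined by $R/\mathfrak m^N$.*
2. *The algebra $R/\mathfrak m^N$ can be read off from the Hochschild cohomology of $\Phi_R$ modulo $(\xi)^m$.*
3. *The algebra read off in this way does not change under first order deformations of $\Phi_R$ modulo $(\xi)^m$.*

Thus partners are rigid points of one Noetherian parameter space, and finiteness follows. It is essential that $N$ and $m$ do not depend on the partner.

Several ingredients are borrowed. The passage from central elements to curved deformations is a form of Koszul duality, see Preygel [Pr]. The exact sequence in Subsection 2.2 is a version of the one behind Keller's theorem on singular Hochschild cohomology [Ke2]. The last step is an algebraic form of Mather's lemma [Ma].

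### 1.5. Contents and Structure

Section 2 describes the Hochschild complex of a singularity category together with the action of $x_1,\dots,x_e$. Section 3 derives bounds which hold for all partners at once. Section 4 combines both to prove Theorem 1.2. Section 5 proves Theorem 1.5 and depends only on Section 2. Section 6 is independent of the rest.

## 2. Hochschild complexes of singularity categories

We compare the Hochschild complexes of a ring and of its singularity category. The main point is Proposition 2.4, which shows that the difference between them almost disappears after twisting by $\Phi_R$.

### 2.1. Models and mixed complexes

Fix the dg singularity category $\mathcal T$ of a Gorenstein isolated singularity and an integer $d\ge0$. A *model* is a finitely generated Gorenstein $\mathbb C$-algebra $R$ of pure dimension $d$ such that

- the dualizing module of $R$ is free;
- $R$ has exactly one singular point $\mathfrak m$;
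- $\mathcal D^{dg}_{sg}(R)$ is Morita equivalent to $\mathcal T$.

Isolated singularities are algebraizable [Ar, Theorem 3.8], and completion changes the singularity category only by direct summands [Or2]. So every $d$-dimensional partner is the completion of a model. We may shrink $\operatorname{Spec}R$ around $\mathfrak m$. Thus we assume that $\mathfrak m=(x_1,\dots,x_e)$, where $e>d$ is the embedding dimension, and that the $dx_i$ generate $\Omega^1_R$.

Let $\mathcal A$ be an $R$-linear dg category and $\mathcal M$ a bimodule. We write $C(\mathcal A,\mathcal M)$ for the Hochschild cochain complex *over $\mathbb C$*, with differential $\partial$, and put $C(\mathcal A)=C(\mathcal A,\mathcal A)$. Signs follow the Koszul rule and are mostly suppressed. For $x\in R$, inserting $x\cdot\mathrm{id}$ in all possible positions defines an operator of degree $-1$:
$$(\iota_xc)(a_1,\dots,a_n)=\sum_j\pm\, c(a_1,\dots,a_j,x,a_{j+1},\dots,a_n).$$
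We choose its sign so that it is the Gerstenhaber bracket $[x,-]$ on $C(\mathcal A)$. These operators anticommute, and
$$\partial\iota_x+\iota_x\partial=\pm(x_{\rm left}-x_{\rm right}),\tag{2.1}$$
where the right hand side refers to the two actions of $x$ on $\mathcal M$. Put $\iota_i=\iota_{x_i}$.

A *mixed complex* is a dg module over the exterior algebra $\Lambda=\Lambda(\iota_1,\dots,\iota_e)$. If the two actions of $R$ on $\mathcal M$ agree, then $C(\mathcal A,\mathcal M)$ is an $R$-linear mixed complex. For a mixed complex $X$ and $m\ge1$, put
$$X_m=\Bigl(X\otimes\mathbb C[\xi_1,\dots,\xi_e]/(\xi)^m,\ \ \partial+\sum_i\xi_i\iota_i\Bigr),\qquad\deg\xi_i=2.$$
The functor $X\mapsto X_m$ is exact and preserves quasi-isomorphisms.

### 2.2. An exact sequence

Let $\mathcal D$ be the dg category of right bounded complexes of finitely generated projective $R$-modules with bounded cohomology. The maps with only finitely many non-zero components form a dg ideal $\mathcal P(F,G)=G\otimes_RF^*$. The quotient $\mathcal C=\mathcal D/\mathcal P$ computes stable cohomology, see [AV]. Hence $\mathcal D\to\mathcal C$ is a model for the dg quotient functor onto $\mathcal D^{dg}_{sg}(R)$.

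The terms of $\mathcal P(F,G)$, $\mathcal D(F,G)$ and $\mathcal C(F,G)$ are flat $R$-modules. For an $R$-module $L$, we therefore obtain an exact sequence of mixed complexes
$$0\to\mathsf I(L)\to\mathsf D(L)\to\mathsf Z(L)\to0\tag{2.2}$$
by applying $C(\mathcal D,-)$ to $\mathcal P\otimes_RL$, $\mathcal D\otimes_RL$ and $\mathcal C\otimes_RL$. Each term is an exact functor of $L$. We omit $L$ if $L=R$. If $L$ is finitely generated of finite projective dimension, then $\mathsf Z(L)\simeq\mathsf Z\otimes^{\mathbf L}_RL$, and likewise for $\mathsf I$ and $\mathsf D$.

We write $C_*$ for Hochschild chains, and we put
$$h=\dim HH^0(\mathcal T).$$

**Proposition 2.1.** *Let $R$ be a model.*

*(a) The natural map $C(\mathcal C)\to\mathsf Z$ is a quasi-isomorphism of mixed complexes. So is $\mathsf D(L)\to C(R,L)$, if $L$ is finitely generated of finite projective dimension.*

*(b) We have $\mathsf I\simeq C_*(R)[-d]$ in $\mathcal D(R)$, and $H^i\mathsf I(\mathbb C)\cong\operatorname{Tor}^R_{d-i}(\mathbb C,\mathbb C)$.*

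*(c) The spaces $HH^n(\mathcal T)=H^n\mathsf Z$ are finite dimensional and annihilated by $\mathfrak m^h$.*

*Proof.* (a) The first claim holds because a dg quotient functor is a homological epimorphism. For $L=R$, the second claim is the restriction theorem of Lowen and Van den Bergh [LV]. The general case follows by resolving $L$.

(b) The dg category $\mathcal D$ is smooth [Lu]. Since the dualizing module is free, the inverse dualizing bimodule of $\mathcal D$ is $\mathcal D[-d]$, see [BD, Proposition 5.12]. So there are quasi-isomorphisms
$$C(\mathcal D,\mathcal M)\simeq C_*(\mathcal D,\mathcal M)[-d]\tag{2.3}$$
which are natural in $\mathcal M$. In particular, they are $R$-linear for our bimodules.

The bimodule $\mathcal P=\mathcal D(R,-)\otimes_R\mathcal D(-,R)$ is induced from the full subcategory with the single object $R$. Hence $C_*(R)\to C_*(\mathcal D,\mathcal P)$ is a quasi-isomorphism. Next,
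$$\mathcal P(F,G)\otimes_R\mathbb C=(G\otimes_R\mathbb C)\otimes_{\mathbb C}\operatorname{Hom}_R(F,\mathbb C).$$
The second factor is represented by a resolution of $\mathbb C$. So the Hochschild homology of this bimodule is $\operatorname{Tor}^R(\mathbb C,\mathbb C)$.

(c) By (a), (b) and (2.2), the $R$-modules $H^n\mathsf Z$ are finitely generated. For $x\in\mathfrak m$, the bimodule $\mathcal C[x^{-1}]$ is acyclic, so $\mathsf Z[x^{-1}]$ is acyclic by (2.3). Thus $H^n\mathsf Z$ has finite length. The image of $R$ in $HH^0(\mathcal C)$ is a local algebra of dimension at most $h$. Hence $\mathfrak m^h$ maps to zero, and it annihilates all of $HH^*(\mathcal C)$. ∎

Let $\mathbb L$ be the cotangent complex of $R$ and $T^j(R,L)=\operatorname{Ext}^j_R(\mathbb L,L)$. We use the Hodge decomposition [Qu]
$$C_*(R)\simeq\bigoplus_{p\ge0}\Lambda^p\mathbb L[p].\tag{2.4}$$
It makes $T^j(R,L)$ a natural direct summand of $HH^{j+1}(R,L)$. For $j=1$, this summand consists of the classes of symmetric cocycles.

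**Lemma 2.2.** *For $j\ge1$, the map $T^j(R,R)\to H^{j+1}\mathsf Z$ is injective. In particular, $\mathfrak m^h$ annihilates $T^j(R,R)$.*

*Proof.* Put $n=j+1$. An element $\theta$ of the kernel is the image of some $\beta\in H^n\mathsf I=HH_{d-n}(R)$. The module $T^j(R,R)$ has finite length, and so has the kernel of $H^n\mathsf I\to H^n\mathsf D$. Hence $\beta$ is $\mathfrak m$-torsion. If $n\ge d$, then $HH_{d-n}(R)$ is $0$ or $R$, and $\beta=0$.

Let $n<d$ and $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. By (2.4), $\beta$ has components $\beta_p$ with $p\le d-n$, and $\beta_p$ restricts to a class in $H^{p-d+n}(U,\Omega^p_U)$. This class vanishes for degree reasons if $p<d-n$, and because $\beta$ is torsion if $p=d-n$. So $\beta$ lifts to $H^n(\mathbf R\Gamma_{\mathfrak m}\mathsf I)$, and $\theta$ comes from $H^n(\mathbf R\Gamma_{\mathfrak m}\mathsf D)$. This group is zero. Indeed, $\mathsf D$ is quasi-isomorphic to a complex of projective modules in degrees $\ge0$, and $R$ has depth $d>n$ at $\mathfrak m$. ∎

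### 2.3. The twisted complex

**Lemma 2.3.** *The $\Lambda$-module $H=H^*\mathsf I(\mathbb C)$ is free, and its socle lies in negative degrees.*

*Proof.* Let $B_j=R/(\mathfrak m^2,x_i:i\ne j)$. We make it a bimodule by letting $R$ act naturally on the left and through $\mathbb C$ on the right. It is an extension of $\mathbb C$ by $\mathbb C$. So the $\mathcal D$-bimodule $(F,G)\mapsto G\otimes_RB_j\otimes_RF^*$ is an extension of $\mathcal P\otimes_R\mathbb C$ by itself. Let $\eta_j\colon H\to H$ be the connecting map. Applying (2.1) to the middle term gives
$$\iota_i\eta_j+\eta_j\iota_i=\pm\delta_{ij}.$$
If $s$ lies in the socle of $H$, it follows that $\iota_e\cdots\iota_1\eta_1\cdots\eta_es=\pm s$. So the socle is contained in a free submodule. Since $\Lambda$ is local and selfinjective, this submodule is all of $H$. By Proposition 2.1(b), $H$ lies in degrees $\le d$. Hence its socle lies in degrees $\le d-e<0$. ∎

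**Proposition 2.4.** *Let $L$ be a finitely generated module with $\mathfrak m^\ell L=0$. Then*
$$H^i(\mathsf I(L)_{m+\ell})\longrightarrow H^i(\mathsf I(L)_m)$$
*is zero for all $i\ge0$ and $m\ge1$.*

*Proof.* The long exact sequences for $0\to\mathfrak mL\to L\to L/\mathfrak mL\to0$ and induction on $\ell$ reduce us to $L=\mathbb C$ and $\ell=1$. Since $H$ is free, the Koszul complex $(H\otimes\mathbb C[\xi],\sum\xi_i\iota_i)$ has cohomology only in $\xi$-degree zero, where it is the socle of $H$.

Let $z$ be a cocycle of degree $i\ge0$ in $\mathsf I(\mathbb C)_{m+1}$, and suppose that its lowest term has $\xi$-degree $p<m$. This term defines a cycle in the Koszul complex. If $p=0$, the cycle is zero by Lemma 2.3. If $p>0$, it is a boundary. In both cases we can increase $p$ by adding a coboundary to $z$. So we may assume that $z$ is divisible by $(\xi)^m$. ∎

## 3. Uniform bounds

In this section we bound several invariants of a model in terms of $\mathcal T$ and $d$. We use the constants
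$$\lambda=2h+1,\qquad r=(d+1)h,\qquad N=\lambda(4r+2).$$

### 3.1. Embedding dimension and Loewy length

The argument for part (b) below is related to the use of syzygies of Ulrich modules on linear sections by Faenzi and Pons-Llopis [FP].

**Lemma 3.1.** *Let $R$ be a model.*

*(a) We have $e\le d+\dim HH^{-2}(\mathcal T)$.*

*(b) After shrinking $\operatorname{Spec}R$, there is a regular sequence $t_1,\dots,t_d$ such that $\mathfrak q=(t_1,\dots,t_d)$ satisfies $\mathfrak m^\lambda\subseteq\mathfrak q\subseteq\mathfrak m$.*

*Proof.* (a) By (2.2), $HH^{-2}(\mathcal T)\cong HH_{d+1}(R)$. This module has the summand $\Omega_R^{d+1}$, which needs $\binom e{d+1}\ge e-d$ generators.

(b) We may replace $R$ by its completion, provided that the $t_i$ are $\mathbb C$-linear combinations of the $x_j$. The ideal $\mathfrak m^h$ acts as zero on $\mathcal D_{sg}(R)$. By Buchweitz's equivalence [Bu], multiplication by $y\in\mathfrak m^h$ on a maximal Cohen–Macaulay module factors through a free module.

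If $d=0$, apply this to $R/\mathfrak m^{h+1}$. We obtain $\mathfrak m^h\subseteq(0:\mathfrak m^{h+1})+\mathfrak m^{h+1}$, and therefore $\mathfrak m^{2h+1}=0$.

Let $d\ge1$. Choose general linear combinations $t_1,\dots,t_d$ of the $x_j$. Their initial forms are a filter-regular system of parameters of $\operatorname{gr}_{\mathfrak m}R$. Put $t'=(t_1,\dots,t_{d-1})$ and $R'=R/(t')$, and let $K$ be the Koszul complex on $t'$. For $n\gg0$, the sequence
$$\cdots\to\mathfrak m^{n-2}K_2\to\mathfrak m^{n-1}K_1\to\mathfrak m^n\to\mathfrak m^nR'\to0\tag{3.1}$$
is exact. Indeed, the higher Koszul homology of the initial forms has finite length. By completeness, this gives exactness at the $K_j$ and injectivity of the maps $\mathfrak m^{n+1}/t'\mathfrak m^n\to\mathfrak m^n/t'\mathfrak m^{n-1}$. The Artin–Rees lemma then gives exactness at $\mathfrak m^n$.

Fix $n\gg0$, put $M=\mathfrak m^nR'$, and let $F$ be the minimal free resolution of $M$ over $R$. The inclusion $M\subseteq R'$ lifts to a chain map $\psi\colon F\to K$ with values in $\mathfrak m^nK$. To construct $\psi_j$, note that $\psi_{j-1}\partial$ takes values in $\mathfrak m^{n+1}K_{j-1}$ by minimality, and use (3.1).

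The module $X=\operatorname{coker}(F_d\to F_{d-1})$ is maximal Cohen–Macaulay, and $\psi_{d-1}$ induces a map $\rho\colon X/t'X\to M$. For every $R'$-module $L$, we have $\operatorname{Tor}^R_{d-1}(L,R')\cong L$ naturally. For $L=M$, this Tor group is a submodule of $X/t'X$. The restriction of $\rho$ to it computes $\operatorname{Tor}_{d-1}^R(-,R')$ of the inclusion $M\subseteq R'$, so it is an isomorphism onto $M$. Hence $M$ is a direct summand of $X/t'X$.

Consequently, multiplication by $y\in\mathfrak m^h$ on $M$ factors through a free $R'$-module. This means that $y\in(R':M)M$, where the colon is taken in the total quotient ring of $R'$. For $n\gg0$ we have $M=t_d^nB$, where $B$ is the ring $R'[\mathfrak m/t_d]$. Thus $y\in(R':B)B=R':B$. It follows that
$$\mathfrak m^{h+1}R'\subseteq t_d\,\mathfrak m^hB\subseteq t_dR',$$
so $\mathfrak m^{h+1}\subseteq\mathfrak q$. ∎

From now on, every model is equipped with such an ideal $\mathfrak q$.

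### 3.2. Finite determinacy

**Lemma 3.2.** *Let $R$ be a model or its localization at $\mathfrak m$, and let $\mathfrak p$ be an $\mathfrak m$-primary ideal generated by $d$ elements. Let $X$ be a complex such that $\mathfrak m^u$ annihilates $H^i(X)$ for all $i\ge j$, where $u\geq1$. Then, for all $n\ge0$, the map*
$$H^j(X\otimes^{\mathbf L}_R\mathfrak p^{n+(d+1)u})\longrightarrow H^j(X\otimes^{\mathbf L}_R\mathfrak p^n)$$
*is zero.*

*Proof.* The generators of $\mathfrak p$ form a regular sequence. So $\mathfrak p^n$ has a free resolution of length at most $d$, obtained by base change from the linear resolution of $(t_1,\dots,t_d)^n$ over $\mathbb C[t_1,\dots,t_d]$. The inclusion $\mathfrak p^{n+u}\subseteq\mathfrak p^n$ lifts to a chain map with entries in $\mathfrak p^u$.

These resolutions filter the tensor products in at most $d+1$ steps, with subquotients which are sums of copies of $X[p]$, $p\ge0$. Our chain map is zero on $H^j$ of each subquotient. Hence a composition of $d+1$ such maps is zero on $H^j$. ∎

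Apply this to $X=\mathbf R\operatorname{Hom}_R(\mathbb L,R)$. By Lemma 2.2,
$$T^j(R,\mathfrak p^{n+r})\to T^j(R,\mathfrak p^n)\quad\text{is zero for all } j\ge1,\ n\ge0.\tag{3.2}$$
We can now run the usual approximation argument, as in Elkik [El], with an explicit bound.

**Proposition 3.3.** *If $(R,\mathfrak m)$ and $(S,\mathfrak n)$ are models with $R/\mathfrak m^N\cong S/\mathfrak n^N$, then $\widehat R\cong\widehat S$.*

*Proof.* We localize both rings. Let $\mathfrak q=(t_1,\dots,t_d)\subseteq S$ be as in Lemma 3.1, and let $\mathfrak p\subseteq R$ be generated by lifts of the $t_i$. Then $\mathfrak m^\lambda\subseteq\mathfrak p$ by Nakayama's lemma. For $n=4r+2$, we obtain an isomorphism
$$\varphi_n\colon R/\mathfrak p^n\to S/\mathfrak q^n$$
which maps $\mathfrak p$ onto $\mathfrak q$. Given such an isomorphism for some $n\ge4r+2$, we construct one for $n+1$ which agrees with it modulo $\mathfrak q^{n-2r}$. The limit is the required isomorphism.

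Choose generators of $\mathfrak p$ which $\varphi_n$ maps to the $t_i$. Both rings are then flat over $\mathbb C[t_1,\dots,t_d]$. So $\varphi_n$ identifies the modules $\mathfrak p^u/\mathfrak p^v$ and $\mathfrak q^u/\mathfrak q^v$ for $v-u\le n$, compatibly with the natural maps.

The obstruction to lifting $R\to S/\mathfrak q^n$ to $S/\mathfrak q^{n+2r+1}$ lies in the source of the natural map
$$T^1(R,\mathfrak p^n/\mathfrak p^{n+2r+1})\to T^1(R,\mathfrak p^{n-r}/\mathfrak p^{n+r+1})\to T^1(R,\mathfrak p^{n-2r}/\mathfrak p^{n+1}).$$
By (3.2) for $j=2$, its image in the middle term comes from $T^1(R,\mathfrak p^{n-r})$. By (3.2) for $j=1$, its image in the last term is zero. This last image is the obstruction to lifting $R\to S/\mathfrak q^{n-2r}$ along the square zero extension $S/\mathfrak q^{n+1}$. So such a lift exists.

The lift agrees with $\varphi_n$ modulo $\mathfrak q^2$. Hence it is surjective and maps $\mathfrak p$ onto $\mathfrak q$. Since $R/\mathfrak p^{n+1}$ and $S/\mathfrak q^{n+1}$ have the same length, it induces an isomorphism $\varphi_{n+1}$. ∎

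## 4. Curved deformations

We attach a finite dimensional algebra to every curved deformation of $\mathcal T$, compute it near $\Phi_R$, and prove the main result. By Lemma 3.1(a), we may fix the embedding dimension $e$. Put
$$m_0=\lambda N+1.$$

### 4.1. The algebra of a curving

Let $\mathcal A$ be a dg category. The complex $C(\mathcal A)$ carries the brace operations $c\{a_1,\dots,a_n\}$, which insert the cochains $a_i$ into $c$ in the given order. Let $\mu$ be the cochain given by the differential and the composition of $\mathcal A$. Then $\partial=[\mu,-]$.

Let $O$ be a commutative $\mathbb C$-algebra. A *curving of level $m$ over $O$* is an element
$$\Phi\in C(\mathcal A)\otimes O\otimes(\xi)/(\xi)^m$$
of total degree $2$ such that $\nu=\mu+\Phi$ satisfies $[\nu,\nu]=0$. In other words, it is a Maurer–Cartan element.

Assume $m>m_0$ and put
$$H(\Phi)=H^0\bigl(C(\mathcal A)\otimes O[\xi]/(\xi)^{m_0},\ [\nu,-]\bigr).$$
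This is an $O$-algebra under the cup product $\pm\nu\{a,b\}$. Differentiating $[\nu,\nu]=0$ shows that the $\partial\Phi/\partial\xi_i$ define classes in $H(\Phi)$. Let $\mathfrak s_n$ be the $O$-span of all products of at least $n$ of these classes. We define the non-unital $O$-algebra
$$\mathfrak r(\Phi)=\mathfrak s_1/\mathfrak s_N.$$
It depends only on $\Phi$ modulo $(\xi)^{m_0+1}$.

**Lemma 4.1.** *The algebra $\mathfrak r(\Phi)$ is unchanged, up to isomorphism, by*

*(a) restriction to a full dg subcategory $\mathcal A'$ for which $C(\mathcal A)\to C(\mathcal A')$ is a quasi-isomorphism;*

*(b) replacing $\nu$ by another curving $e^{\operatorname{ad}g}\nu$, where $g$ has degree $1$ and coefficients in a nilpotent ideal of $O[\xi]/(\xi)^m$.*

*Proof.* (a) Restriction preserves braces. It remains a quasi-isomorphism after twisting, by the $\xi$-adic filtration.

(b) The map $e^{\operatorname{ad}g}$ is an isomorphism of the twisted complexes. For $[\nu,-]$-cocycles $a$ and $b$, the brace relations give, up to Koszul signs,
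$$[g,\nu\{a,b\}]-[g,\nu]\{a,b\}-\nu\{[g,a],b\}-\nu\{a,[g,b]\}=[\nu,g\{a,b\}].$$
Moreover,
$$\partial_{\xi_i}[g,\nu]-[g,\partial_{\xi_i}\nu]=[\partial_{\xi_i}g,\nu].$$
Let $\nu_t,a_t,b_t$ be the images of $\nu,a,b$ under $e^{t\operatorname{ad}g}$. The two identities show that the $t$-derivatives of
$$e^{-t\operatorname{ad}g}(\nu_t\{a_t,b_t\})\qquad\text{and}\qquad e^{-t\operatorname{ad}g}(\partial_{\xi_i}\nu_t)$$
are coboundaries. Both expressions are polynomial in $t$. Hence $e^{\operatorname{ad}g}$ preserves the product and the distinguished classes. ∎

We use two standard facts about curvings over $\mathbb C$ and $\mathbb C[\epsilon]/(\epsilon^2)$.

First, Morita equivalent dg categories are connected by a zigzag of restrictions as in (a), see [Ke1]. These induce bijections on gauge classes of curvings, see [Ko, Section 4]. So we can move curvings between $\mathcal T$ and the category $\mathcal C$ of any model without changing $\mathfrak r$.

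Second, for each $m$ there are an affine scheme $V$ of finite type and a curving of $\mathcal T$ of level $m$ over $\mathcal O(V)$, whose fibres meet every gauge class over $\mathbb C$. Indeed, let $V$ be the Maurer–Cartan locus of a minimal $L_\infty$-model [Ko, Section 4]. It lies in the degree $2$ part of $HH^*(\mathcal T)\otimes(\xi)/(\xi)^m$, which is finite dimensional by Proposition 2.1(c).

### 4.2. The curving of a model

For a model $R$, the element $\Phi_R=\sum\xi_ix_i$ is a curving of $\mathcal C$ of every level. Its twisted complex modulo $(\xi)^m$ is $C(\mathcal C)_m\simeq\mathsf Z_m$.

**Proposition 4.2.** *There is an integer $m_1>m_0$, depending only on $h$ and $d$, such that every model $R$ has the following properties.*

*(a) $\mathfrak r(\Phi_R)\cong\mathfrak m/\mathfrak m^N$.*

*(b) Let $\Psi\in C(\mathcal C)_{m_1}$ be a cocycle of degree $2$ without constant term. Its image in $C(\mathcal C)_{m_0+1}$ is cohomologous to $\sum\xi_ig_i$ for some $g_i\in R$.*

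*Proof.* (a) We have $\partial\Phi_R/\partial\xi_i=x_i$. The kernel $J$ of the ring homomorphism $R\to H(\Phi_R)$ contains $\mathfrak m^{hm_0}$. So it suffices to show $J\subseteq\mathfrak m^N$.

Let $f\in J$ and $L=R/\mathfrak q^N$. By (2.2), the class of $f$ in $H^0(\mathsf D(L)_{m_0})$ comes from $H^0(\mathsf I(L)_{m_0})$. Since $\mathfrak m^{\lambda N}L=0$, Proposition 2.4 shows that $f$ vanishes in $H^0(\mathsf D(L)_1)=L$. Hence $f\in\mathfrak q^N\subseteq\mathfrak m^N$.

(b) Put
$$m=m_0+1,\qquad b=rm,\qquad a=b+r,\qquad m_1=m+\lambda a,$$
and let $L=R/\mathfrak q^a$ and $L'=R/\mathfrak q^b$. The cohomology of $\mathsf Z$ and of $\mathsf Z_m$ is annihilated by $\mathfrak m^{hm}$. By Lemma 3.2, the maps
$$H^2(\mathsf Z)\to H^2(\mathsf Z(L'))\qquad\text{and}\qquad H^2(\mathsf Z_m)\to H^2(\mathsf Z(L')_m)\tag{4.1}$$
are injective.

The connecting map of (2.2) sends $\Psi$ to a class in $H^3(\mathsf I(L)_{m_1})$. By Proposition 2.4, this class vanishes in $H^3(\mathsf I(L)_m)$. So the image of $\Psi$ in $H^2(\mathsf Z(L)_m)$ lifts to
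$$H^2(\mathsf D(L)_m)=H^2(C(R,L)_m).$$
Since $C(R,L)$ lies in non-negative degrees, a lift is represented by a cocycle
$$\psi+\sum\xi_ig_i,\qquad\psi\in C^2(R,L),\quad g_i\in L.$$
The cocycle condition says that $\partial\psi=0$ and $\psi(x_i,-)=\psi(-,x_i)$ for all $i$. The antisymmetrization of a Hochschild $2$-cocycle is a biderivation, and the $dx_i$ generate $\Omega_R^1$. Hence $\psi$ is symmetric and defines a class in $T^1(R,L)$.

By (3.2) for $j=2$, the image of this class in $T^1(R,L')$ lifts to some $\theta\in T^1(R,R)$. The image of $\theta$ in $H^2(\mathsf Z(L'))$ is the constant term of $\Psi$, which is zero. By (4.1) and Lemma 2.2, we get $\theta=0$.

Thus $\psi=\partial\gamma$ for some $\gamma\in C^1(R,L')$. Over $L'$, our cocycle is therefore cohomologous to $\sum\xi_i(g_i-\iota_i\gamma)$. Lift these coefficients to $R$. The injectivity of the second map in (4.1) completes the proof. ∎

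### 4.3. Proof of Theorem 1.2

By fact (c) of the introduction, it suffices to treat partners of a fixed dimension $d$. Suppose that there are infinitely many models with pairwise non-isomorphic completions. By Lemma 3.1(a), we may assume that they have the same embedding dimension $e$.

*Step 1: A family of algebras.* Let $V$ be the scheme of Subsection 4.1 for the level $m_1$. Each of our models $R$ gives a point $v_R\in V$ whose curving corresponds to $\Phi_R$. By Propositions 4.2(a) and 3.3, the algebras $\mathfrak r$ at these points are pairwise non-isomorphic. In particular, the points are distinct. Their Zariski closure contains a smooth irreducible affine variety $B=\operatorname{Spec}O$ of positive dimension in which they are dense. Let $\Phi$ be the curving over $O$.

The twisted complex defining $H(\Phi)$ has a finite filtration whose subquotients are sums of shifts of $C(\mathcal T)\otimes O$. So it is K-flat, and its cohomology modules are finitely generated. After shrinking $B$, we may assume that those in degrees $0,\dots,\dim B$ are free, and that $H(\Phi)/\mathfrak s_1$, $\mathfrak s_1/\mathfrak s_N$ and $\mathfrak s_N$ are free. Since $O$ is regular, the formation of $H(\Phi)$ and $\mathfrak r(\Phi)$ then commutes with every base change. A basis of $\mathfrak r(\Phi)$ defines a morphism
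$$\sigma\colon B\to W=\operatorname{Hom}(\mathbb C^n\otimes\mathbb C^n,\mathbb C^n)$$
to the space of structure constants. The orbits of $G=\mathrm{GL}_n$ on $W$ are the isomorphism classes of algebras.

*Step 2: At $v=v_R$, the image of $d\sigma$ is tangent to the $G$-orbit.* A tangent vector at $v$ gives a curving over $\mathbb C[\epsilon]/(\epsilon^2)$. We move it to the category $\mathcal C$ of $R$. After a gauge transformation with coefficients in $(\xi)$, it has the form $\Phi_R+\epsilon\Psi$, where $\Psi$ is as in Proposition 4.2(b). So, modulo $(\xi)^{m_0+1}$,
$$\Psi=\sum\xi_ig_i+[\mu+\Phi_R,\gamma]\tag{4.2}$$
for some $\gamma$ of degree $1$. The constant term $\gamma_0$ of $\gamma$ is a Hochschild cocycle.

We claim that $g_i\in\mathfrak m$. The coefficient of $\xi_i$ in $\Phi$ defines a morphism $B\to HH^0(\mathcal T)$. On a dense set, its values are nilpotent. So it takes values in the radical, which is a linear subspace. Hence the coefficient of $\xi_i$ in $\Psi$ lies in the radical. By (4.2), this coefficient is the class of $g_i\pm[\gamma_0,x_i]$. The derivation $[\gamma_0,-]$ of $HH^0$ preserves the radical, because the characteristic is zero. So $g_i$ is nilpotent in $HH^0$, which proves the claim.

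By (4.2) and Lemma 4.1(b), applied to $\epsilon\gamma$, we may replace our curving by
$$\Phi'=\sum\xi_i(x_i+\epsilon g_i).$$
There is a ring homomorphism $R[\epsilon]\to H(\Phi')$ which annihilates a power of $\mathfrak m$. Modulo this power, the elements $x_i+\epsilon g_i$ generate the non-unital algebra $\mathfrak m[\epsilon]$. We obtain a surjection
$$(\mathfrak m/\mathfrak m^N)[\epsilon]\to\mathfrak r(\Phi').$$
By Step 1 and Proposition 4.2(a), both sides are free over $\mathbb C[\epsilon]/(\epsilon^2)$ of the same rank. So $\mathfrak r(\Phi')$ is a trivial deformation, as required.

*Step 3: Conclusion.* Let $Y$ be the closure of the image of $G\times B\to W$, $(g,v)\mapsto g\sigma(v)$. It is irreducible. The differential of this map has rank $\dim Y$ over a dense open subset of $B$, and this subset contains some $v_R$. By Step 2, the rank at $(1,v_R)$ is the dimension of the orbit $G\sigma(v_R)$. So this orbit is open in $Y$. Its preimage under $\sigma$ is a non-empty open subset of $B$ and therefore contains infinitely many of our points. The corresponding algebras $\mathfrak r$ are isomorphic. This contradicts Step 1. ∎

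## 5. Complete intersections

For complete intersections, the Hochschild cohomology in degrees $0$ and $2$ already suffices. Let $P=\mathbb C[[x_1,\dots,x_e]]$ and let $f\in P^c$ define an isolated complete intersection singularity. Put
$$M(f)=(f_1,\dots,f_c)P^c+\sum_iP\,\partial_if,$$
so that $T^1=P^c/M(f)$. We use the Mather–Yau theorem of Gaffney and Hauser [GH]: if $f$ and $g$ define isolated complete intersection singularities and $M(f)=M(g)$, then $P/(f)\cong P/(g)$.

**Lemma 5.1.** *Let $R$ be a model of dimension $d\ge1$ which is a complete intersection at $\mathfrak m$. Then $R\to HH^0(\mathcal T)$ is surjective, and $HH^2(\mathcal T)\cong T^1(R,R)$ as $R$-modules.*

*Proof.* We localize at $\mathfrak m$. Then $\Lambda^p\mathbb L$ is a complex of free modules of length $p$ whose higher homology has finite length. For $p\le d$, the acyclicity lemma shows that it resolves $\Omega^p_R$, which therefore has depth at least $d-p$. By (2.4), $H^n\mathsf I=\Omega^{d-n}_R$ for $n\ge0$.

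For $n\ge1$, this module has no submodule of finite length, so it injects into $HH^n(R)$. By (2.2), $HH^0(\mathcal T)$ is a quotient of $R$, and $HH^2(\mathcal T)$ is the cokernel of
$$\Omega_R^{d-2}\to HH^2(R)=T^1(R,R)\oplus\operatorname{Hom}_R(\Omega^2_R,R).$$
The second component of this map is an isomorphism away from $\mathfrak m$. Its source and target have depth at least two if $d\ge2$, and they vanish if $d=1$. So the second component is an isomorphism, and the claim follows. ∎

*Proof of Theorem 1.5.* Let $S$ be a partner of $R$. By fact (c), it is a Gorenstein isolated singularity of the same dimension. Over the complete intersection $R$, the dimensions of the spaces $\operatorname{Hom}_{\mathcal D_{sg}}(X,X[n])$ grow polynomially for $n\to\infty$. Hence so do the Betti numbers of the residue field of $S$, and $S$ is a complete intersection. Both implications are due to Gulliksen [Gu].

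By Lemma 5.1, the two rings have the same codimension $c$, since this is the number of generators of $HH^2$ over $HH^0$. Write $R=P/(f)$ and $S=P/(g)$ with minimal presentations. Two surjections $P\to HH^0(\mathcal T)$ differ by an automorphism of $P$. So we may assume that they agree, and then
$$P^c/M(f)\cong P^c/M(g)$$
as $P$-modules. Both presentations are minimal, so the isomorphism is induced by some $A\in\mathrm{GL}_c(P)$. Thus $M(g)=A\,M(f)=M(Af)$, and the theorem of Gaffney and Hauser gives $R\cong S$. ∎

## 6. Severi–Brauer surfaces

In this section we prove Theorem 1.6. The equivalence comes from a reflection functor. For the singularity $\frac13(1,1,1)$, the underlying description by the Kronecker quiver with three arrows is well known, see [KMV].

Let $R_X=\bigoplus_{n\ge0}H^0(X,\omega_X^{-n})$. Over $\overline K$, this is the third Veronese subring of a polynomial ring in three variables. So it is generated in degree one, and it is a Gorenstein isolated singularity with canonical module $R_X(-1)$.

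*Proof of Theorem 1.6.* An isomorphism of the completions of $R_X$ and $R_{X'}$ would induce an isomorphism of their tangent cones, hence $X\cong X'$. This would give $D\cong D^{op}$, which is impossible because $D$ has order three in the Brauer group.

By [Be], $X$ has a tilting bundle $\mathcal O_X\oplus\mathcal E_1\oplus\mathcal E_2$, where $\mathcal E_i$ becomes $\mathcal O(i)^3$ over $\overline K$. The algebras $D_i=\operatorname{End}(\mathcal E_i)$ are $D$ and $D^{op}$, in an order which is reversed for $X'$. By Orlov's theorem [Or1], the graded singularity category of $R_X$ is $\mathcal D^b(X)/\langle\mathcal O_X\rangle$. So it is the derived category of the hereditary algebra
$$H_X=\begin{pmatrix}D_2&M\\0&D_1\end{pmatrix},\qquad M=\operatorname{Hom}(\mathcal E_1,\mathcal E_2),\qquad\dim_KM=27.$$

Its Serre functor $\mathbb S$ is $(-1)[2]$, by Auslander–Reiten duality. Thus the degree shift $(1)$ is isomorphic to $\mathbb S^{-1}[2]$. This also holds on the dg level. Indeed, a complex of $H_X$-bimodules which induces the identity functor has cohomology only in degree zero, and this cohomology is the diagonal bimodule.

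Forgetting the grading identifies the dg orbit category by $(1)$ with a generating subcategory of $\mathcal D^{dg}_{sg}(\widehat R_X)$, see [KMV]. Hence $\mathcal D^{dg}_{sg}(\widehat R_X)$ is Morita equivalent to the dg orbit category of $\mathcal D^b(H_X)$ by $\mathbb S^{-1}[2]$. Derived equivalences commute with $\mathbb S$, and both singularity categories are idempotent complete. So it remains to show that $H_X$ and $H_{X'}$ are derived equivalent.

The algebra $D_2\otimes_KD_1^{op}\cong D_2\otimes_KD_2$ is isomorphic to $M_3(D_1)$, whose simple module has dimension $27$. So there is a unique $D_2$-$D_1$-bimodule of dimension $27$, and likewise with the roles of $D_1$ and $D_2$ exchanged. Reflection at the sink gives a derived equivalence between $H_X$ and
$$\begin{pmatrix}D_1&\operatorname{Hom}_K(M,K)\\0&D_2\end{pmatrix}.$$
By the uniqueness just observed, this algebra is $H_{X'}$. ∎

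**Remark 6.1.** The two rings become isomorphic over $\overline K$, so Theorem 1.6 does not contradict uniqueness over $\mathbb C$. It shows that a proof of uniqueness in dimension three must use that the ground field is algebraically closed.
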